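\documentclass{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tnorm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\II}{\mathscr{I}}

\swapnumbers \numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Schr\"odinger operators without maximal regularity]
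{Schr\"odinger operators without maximal regularity in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how far sectoriality, R-sectoriality and the $H^\infty$ functional calculus can be from each other for differential operators in $L^p$. For each $p\in(1,\infty)\setminus\{2\}$, we construct a bounded domain in $\R^3$ and a smooth real potential such that the Neumann Schr\"odinger operator is self-adjoint in $L^2$, generates a positive bounded analytic semigroup in $L^p$, and fails to have maximal regularity there. Allowing a magnetic potential, we obtain an operator with a bounded $H^\infty$ calculus in $L^p$ whose angle is larger than the angle of sectoriality. This answers, in $L^p$, a question of Cowling, Doust, McIntosh, and Yagi. Both examples come from a theorem which carries randomized resolvent bounds from triangular matrices to Schr\"odinger operators.
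\end{abstract}

\maketitle

\section{Introduction}

Many parabolic problems are solved by showing that the linear equation $u'+Hu=f$ has maximal regularity, which means that $u'$ and $Hu$ are as integrable as $f$. Br\'ezis asked whether this is automatic when $-H$ generates an analytic semigroup in $L^p$. Kalton and Lancien \cite{KL} showed that it is not, and Weis \cite{W1} identified the missing condition as R-sectoriality. The counterexamples of \cite{KL}, and the explicit ones of Fackler \cite{F1}, are multipliers for conditional Schauder decompositions. For differential operators the known results point the other way. Maximal regularity follows from contractivity in the whole $L^p$ scale \cite{La}, from positivity together with contractivity in one $L^p$ space \cite{W2}, and from Gaussian or generalized Gaussian bounds \cite{HP,BK}.

This has left three questions which, to our knowledge, have remained open; see \cite{F2,KuW} for surveys of the area.
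\begin{enumerate}
\item Can an elliptic differential operator generate a bounded analytic semigroup in $L^p$ without having maximal regularity?
\item Can a \emph{positive} bounded analytic semigroup in $L^p$ fail maximal regularity? Fackler \cite{F3} found such semigroups on the lattices $\ell^p(\ell^q)$ with $p\neq q$, and left the case of $L^p$ open.
\item If an operator has a bounded $H^\infty$ calculus in $L^p$, must the angle of the calculus equal the angle of sectoriality? In Hilbert spaces it must. Cowling, Doust, McIntosh, and Yagi \cite{CDMY} raised the question for Banach spaces. Kalton \cite{Ka} gave a counterexample on a uniformly convex space, and Kalton, Lorist, and Weis \cite{KLW} gave one on a closed subspace of $L^p$, but not on $L^p$ itself.
\end{enumerate}

In this paper, we answer all three for every $p\neq2$. A single self-adjoint operator $-\Delta+V$, with Neumann conditions on a bounded domain in $\R^3$, shows that the answer to (1) and (2) is yes. The answer to (3) is no. In fact, an operator in $L^p$ can have sectoriality angle $0$ and any prescribed $H^\infty$ angle in $(0,\pi)$, and the two angles can differ for a magnetic Schr\"odinger operator.

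There are two difficulties. The first is to produce non-R-bounded resolvents while keeping positivity, since nested conditional expectations, the obvious source of positive Schauder multipliers, are R-bounded. We use triangular matrices instead. The second is to pass from matrices to differential operators. A domain can imitate a matrix only in a bounded range of frequencies, whereas sectoriality and the functional calculus involve all frequencies.

Here our argument loosely resembles one of Hyt\"onen, McIntosh, and Portal \cite{HMP}. They proved that, for Hodge-Dirac operators which Hodge-decompose $L^p$ for an open range of exponents, a bounded $H^\infty$ calculus is equivalent to R-bisectoriality, with the same angle. This let them replace the calculus, which is hard to perturb, by randomized resolvent bounds, which pass to nearby operators through a Neumann series. We detect the failure of maximal regularity, and the angle of the calculus, through randomized resolvent bounds for matrices. A sequence of Neumann series arguments then carries these bounds to a differential operator. At each step we perturb the difference between the resolvent and that of a contractive reference operator. This difference decays quadratically, so the high frequencies do no harm.

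Several ingredients are borrowed. Triangular operator matrices with lacunary diagonals go back to McIntosh and Yagi \cite{MY}, and lacunary multipliers on spaces of Rademacher sums appear in \cite{KL}. The approximation of a weighted graph by rooms joined by thin tubes is classical in $L^2$ spectral theory; see \cite{CdV,HSS}. We prove the version that we need.

The plan is the following. Section~\ref{sec:prelim} contains the definitions and the results that we quote. In Section~\ref{sec:main}, we describe the operators and state the theorems. In Section~\ref{sec:matrices}, we construct two families of matrices and estimate their resolvents. Section~\ref{sec:stab} contains the perturbation lemma. In Section~\ref{sec:block}, we realize one matrix on a Lipschitz domain. In Section~\ref{sec:proofs}, we join infinitely many such domains and complete the proofs.

\section{Preliminaries}\label{sec:prelim}

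All $L^p$ spaces are complex, over $\sigma$-finite measure spaces, and $1<p<\infty$ unless we say otherwise. We write $a\lesssim b$ if $a\leq Cb$ with $C$ independent of the relevant parameters. For $0<\theta<\pi$, let
\[
 \Sigma_\theta:=\{z\neq0:|\arg z|<\theta\},\qquad
 \Lambda_\theta:=\C\setminus\Sigma_\theta,\qquad R(z,A):=(z-A)^{-1}.
\]

\begin{definition}
The \emph{R-bound} $\RR(\mathscr T)$ of a family $\mathscr T$ of operators between $L^p$ spaces is the least $C\in[0,\infty]$ such that
\[
 \Big\|\Big(\sum_k|T_kf_k|^2\Big)^{1/2}\Big\|_p
 \leq C\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p
\]
for all finite sequences $T_k\in\mathscr T$ and $f_k\in L^p$.
\end{definition}

By Khintchine's inequality, this is equivalent to the usual definition with random signs. The R-bound of a single operator is its norm. R-bounds are subadditive, submultiplicative, and unchanged by taking adjoints. For an $\ell^p$-direct sum of families, the R-bound is the supremum of the R-bounds of the summands. Minkowski's inequality gives
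\begin{equation}\label{eq:intR}
 \RR\Big\{\int h(\zeta)E(\zeta)\ud\zeta:|h|\leq1\Big\}\leq\int\norm{E(\zeta)}\,|\mathrm d\zeta|.
\end{equation}

\begin{definition}
A closed, densely defined operator $A$ in $L^p$ is \emph{sectorial} if, for some $\theta<\pi$, the operators $zR(z,A)$, $z\in\Lambda_\theta\setminus\{0\}$, exist and are uniformly bounded. The infimum of these $\theta$ is $\omega(A)$. We put
\[
 \RR_\theta(A):=\RR\{zR(z,A):z\in\Lambda_\theta\setminus\{0\}\}.
\]
The operator is \emph{R-sectorial} if $\RR_\theta(A)<\infty$ for some $\theta<\pi$, and the infimum of these $\theta$ is $\omega_R(A)$.
\end{definition}

Let $H_0^\infty(\Sigma_\nu)$ consist of the bounded holomorphic functions on $\Sigma_\nu$ with power decay at $0$ and $\infty$. For such $f$ and $\omega(A)<\nu'<\nu$, one sets
\[
 f(A):=\frac1{2\pi i}\int_{\partial\Sigma_{\nu'}}f(z)R(z,A)\ud z .
\]
Let $\mathscr H_\nu(A)$ be the least $C\in[0,\infty]$ such that $\norm{f(A)}\leq C\norm f_\infty$ for all these $f$. The operator has a \emph{bounded $H^\infty$ calculus} if $\mathscr H_\nu(A)<\infty$ for some $\nu<\pi$, and the infimum of these $\nu$ is $\omega_{H^\infty}(A)$. For a matrix with spectrum in $(0,\infty)$, the same bound holds for all bounded holomorphic $f$, by approximation. The quantities $\RR_\theta(A)$ and $\mathscr H_\nu(A)$ do not change when $A$ is multiplied by a positive number.

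If $\omega(A)<\pi/2$, then $-A$ generates a bounded analytic semigroup. We say that $A$ has \emph{maximal $L^q$-regularity on $(0,T)$} if $u(t)=\int_0^te^{-(t-s)A}f(s)\ud s$ satisfies $u',Au\in L^q(0,T;L^p)$ for every $f\in L^q(0,T;L^p)$.

We quote three results.

\begin{theorem}\label{thm:known}
Let $1<p<\infty$ and $\omega_p:=\arcsin|1-2/p|$.
\begin{itemize}
\item[(a)] \textup{(\cite{W1}, with \cite{Do} for finite $T$.)} Let $A$ be invertible in $L^p$ with $\omega(A)<\pi/2$, and let $1<q<\infty$ and $0<T\leq\infty$. Then $A$ has maximal $L^q$-regularity on $(0,T)$ if and only if it is R-sectorial with $\omega_R(A)<\pi/2$.
\item[(b)] \textup{(\cite[Theorem 5.3]{KW}.)} An operator with a bounded $H^\infty$ calculus in $L^p$ is R-sectorial, and $\omega_R(A)\leq\omega_{H^\infty}(A)$.
\item[(c)] \textup{(\cite{CD}; see \cite{Co} for a larger angle.)} If $A$ is self-adjoint in $L^2$ and $e^{-tA}$ is contractive in $L^1$ and $L^\infty$ for $t>0$, then $\omega_{H^\infty}(A)\leq\omega_p$ in $L^p$.
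\end{itemize}
\end{theorem}

\begin{definition}
We call $K$ a \emph{reference operator} if $K-I$ satisfies the hypotheses of Theorem~\ref{thm:known}(c).
\end{definition}

A reference operator satisfies $\norm{K^{-1}}_{L^q\to L^q}\leq1$ for $1\leq q\leq\infty$. For $\theta>\omega_p$, there is $C_0=C_0(p,\theta)$ such that every reference operator satisfies, in $L^p$,
\begin{equation}\label{eq:ref}
 \sup_{z\in\Lambda_\theta}(1+|z|)\norm{R(z,K)}\leq C_0,\qquad
 \RR_\theta(K)\leq C_0,\qquad \mathscr H_\nu(K)\leq C_0\quad(\nu\geq\theta).
\end{equation}
For each $K$ this follows from (b) and (c). The constant is uniform because a countable direct sum of reference operators is again one.

\section{Main results}\label{sec:main}

We first specify the operators. We then state the results on maximal regularity and on angles, and finally the transference theorem from which they follow.

\subsection{The operators}
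Let $\Omega\subset\R^3$ be a bounded domain, that is, a bounded connected open set. Suppose that, up to a null set, $\Omega$ is the union of disjoint Lipschitz subdomains $\Omega_1,\Omega_2,\dots$, and that each compact subset of $\Omega$ meets only finitely many of them. Let $V\in C^\infty(\Omega;\R)$ and $\ba\in C^\infty(\Omega;\R^3)$ be bounded on each $\Omega_j$, with $\operatorname{curl}\ba=0$. Assume that
\[
 \fh_j(u):=\int_{\Omega_j}|\nabla u-i\ba u|^2+V|u|^2\geq0\qquad\text{for all }u\in H^1(\Omega_j).
\]
The form $\fh:=\sum_j\fh_j$ is defined on those $u\in L^2(\Omega)\cap H^1_{\rm loc}(\Omega)$ which belong to every $H^1(\Omega_j)$ and make the sum finite. It is non-negative, closed, and densely defined.

\begin{definition}\label{def:H}
The self-adjoint operator $H$ associated with $\fh$ is called a \emph{magnetic Neumann Schr\"odinger operator}. We drop the word ``magnetic'' if $\ba=0$. For $p>2$, we let $H_p$ be the part of $H$ in $L^p(\Omega)$, and $H_{p'}$ the adjoint of $H_p$.
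\end{definition}

Thus $Hu=-(\nabla-i\ba)^2u+Vu$ in the sense of distributions. The Neumann condition holds in the usual weak sense, tested against all $H^1(\Omega)$ functions which vanish outside finitely many $\Omega_j$. In our examples the $\Omega_j$ are polyhedra shrinking to one boundary point. If $\ba=0$, then $\fh(|u|)=\fh(u)$ for real $u$, so $e^{-tH}$ preserves positivity by the Beurling--Deny criterion.

\subsection{Maximal regularity}
The following is our main result. Like the other theorems of this section, it is proved in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:MR}
Let $p\in(1,\infty)\setminus\{2\}$ and $\omega_p<\theta<\pi/2$. There is a Neumann Schr\"odinger operator $H=-\Delta+V$ on a bounded domain $\Omega\subset\R^3$ with the following properties.
\begin{itemize}
\item[(a)] $H_p$ is invertible, $\omega(H_p)\leq\theta$, and $-H_p$ generates a positive bounded analytic semigroup in $L^p(\Omega)$.
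\item[(b)] $H_p$ is not R-sectorial, and it fails maximal $L^q$-regularity on $(0,T)$ for all $1<q<\infty$ and $0<T\leq\infty$.
\end{itemize}
\end{theorem}

A change in one parameter shows that the equivalence of \cite{HMP} between R-sectoriality and the calculus does not extend to this class.

\begin{theorem}\label{thm:nocalc}
For the same $p$ and $\theta$, there is a Neumann Schr\"odinger operator such that $H_p$ satisfies \textup{(a)} above and has maximal regularity, but has no bounded $H^\infty$ calculus of any angle.
\end{theorem}

\begin{remark}
In Theorem~\ref{thm:MR}, the potential is necessarily unbounded below. Otherwise a shift of $H$ would generate a symmetric contraction semigroup, and Theorem~\ref{thm:known} would give maximal regularity on bounded intervals. Our domains are rough and depend on $\max(p,p')$. We make no claim about smooth domains or the whole space.
\end{remark}

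\subsection{The angle of the functional calculus}

\begin{theorem}\label{thm:angle}
Let $p\in(1,\infty)\setminus\{2\}$ and $0<\varphi<\pi$.
\begin{itemize}
\item[(a)] In each of $\ell^p$ and $L^p(0,1)$, there is an invertible operator $A$ with a bounded $H^\infty$ calculus such that $\omega(A)=0$ and $\omega_R(A)=\omega_{H^\infty}(A)=\varphi$.
\item[(b)] If $\omega_p<\theta<\varphi$, there is a magnetic Neumann Schr\"odinger operator such that $H_p$ is invertible, has a bounded $H^\infty$ calculus, and satisfies $\omega(H_p)\leq\theta$ and $\omega_R(H_p)=\omega_{H^\infty}(H_p)=\varphi$.
\end{itemize}
\end{theorem}

For $\theta<\pi/2<\varphi$, part (b) gives the generator of a bounded analytic semigroup which has a bounded $H^\infty$ calculus and still fails maximal regularity.

\subsection{From matrices to differential operators}

\begin{definition}
Let $X$ be a finite set with counting measure. A matrix $A$ on $\ell^p(X)$ is \emph{admissible} if there are a function $\deg:X\to\Z$ and a splitting $A=D+U$ such that $D$ is Hermitian and positive definite, $D_{xy}=0$ unless $\deg x=\deg y$, and $U_{xy}=0$ unless $\deg x<\deg y$.
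\end{definition}

An admissible matrix has the same spectrum as $D$, which lies in $(0,\infty)$.

\begin{theorem}\label{thm:transfer}
Let $2<p<\infty$ and $\omega_p<\theta<\pi$. Let $A_j$, $j\geq1$, be admissible matrices on spaces $\ell^p(X_j)$ with
\begin{equation}\label{eq:unif}
 \sup_j\sup_{z\in\Lambda_\theta}\norm{zR(z,A_j)}<\infty .
\end{equation}
Then there is a magnetic Neumann Schr\"odinger operator such that $H_p$ is invertible, $\omega(H_p)\leq\theta$, and, for every $\nu\in(\theta,\pi)$,
\[
 \RR_\nu(H_p)<\infty\iff\sup_j\RR_\nu(A_j)<\infty,\qquad
 \mathscr H_\nu(H_p)<\infty\iff\sup_j\mathscr H_\nu(A_j)<\infty .
\]
If all off-diagonal entries of all $A_j$ are real and non-positive, one can take $\ba=0$.
\end{theorem}

\section{Properties of the matrices}\label{sec:matrices}

In this section $2<p<\infty$. The implicit constants may depend on $p$ and on the angles, but not on $n$.

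\subsection{Matrices which generate positive semigroups}
Let $n\geq1$ and $Y:=\{1,\dots,2^n\}$. Let $\II$ be the family of dyadic intervals
\[
 I=\{(i-1)2^l+1,\dots,i2^l\}\subseteq Y,\qquad 0\leq l\leq n.
\]
For $x\in Y$ and $I\in\II$, put
\[
 \sigma_x:=4^{-x},\qquad \rho_I:=\tfrac12\,4^{-\max I},\qquad T(x,I):=|I|^{-1/p}1_I(x).
\]
We regard $\sigma$ and $\rho$ as diagonal matrices, and $T$ as an operator from $\ell^p(\II)$ to $\ell^p(Y)$. For $0<\tau\leq1$, define on $\ell^p(Y\sqcup\II)$ the matrix
\[
 A_{n,\tau}:=\begin{pmatrix}\sigma&-\tau\sigma T\\0&\rho\end{pmatrix}.
\]
It is admissible, with degree $0$ on $Y$ and $1$ on $\II$, and its off-diagonal entries are non-positive.

For $i\in\Z$, let $T_i$ be the matrix with entries $T(x,I)1_{\{x\leq i\leq\max I\}}$.

\begin{lemma}\label{lem:T}
We have
\[
 \norm T=(n+1)^{1/p'},\qquad \sup_i\norm{T_i}\lesssim1,\qquad
 \RR\{T_i:i\in\Z\}\lesssim(n+1)^{1/2-1/p}.
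\]
\end{lemma}

\begin{proof}
Each $x$ lies in $n+1$ intervals, so H\"older's inequality gives
\[
 |Tf(x)|^p\leq(n+1)^{p-1}\sum_{I\ni x}\frac{|f(I)|^p}{|I|}.
\]
Summing over $x$, we get $\norm T\leq(n+1)^{1/p'}$. Equality is attained at $f(I)=|I|^{1/p}$.

If $T_i(x,I)\neq0$, then $I$ contains both $x$ and $i$. Let $I_0\subset\dots\subset I_n$ be the intervals containing $i$, and let $I_{-1}:=\varnothing$. For $x\in I_l\setminus I_{l-1}$ we have $|T_if(x)|\leq\sum_{k\geq l}2^{-k/p}|f(I_k)|$. There are at most $2^l$ such $x$, so
\[
 \norm{T_if}_p^p\leq\sum_l\Big(\sum_{k\geq l}2^{-(k-l)/p}|f(I_k)|\Big)^p\lesssim\norm f_p^p
\]
by Young's inequality.

Finally, consider the map $(f_k)\mapsto(T_{i_k}f_k)$. On $\ell^p(\ell^p)$ its norm is $\lesssim1$. On $\ell^p(\ell^1)$ its norm is at most $\norm T$, because $0\leq T_i\leq T$. We reach $\ell^p(\ell^2)$ by complex interpolation with the parameter $\vartheta$ given by $\vartheta/p'=1/2-1/p$. This yields the last estimate.
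\end{proof}

\begin{proposition}\label{prop:A}
For all $\theta,\nu\in(0,\pi)$, the matrix $A=A_{n,\tau}$ satisfies
\begin{itemize}
\item[(a)] $\sup_{z\in\Lambda_\theta}\norm{zR(z,A)}\lesssim1$;
\item[(b)] $\frac\tau3(n+1)^{1/2-1/p}\leq\RR_\theta(A)\lesssim1+\tau(n+1)^{1/2-1/p}$;
\item[(c)] $\mathscr H_\nu(A)\gtrsim\tau(n+1)^{1/p'}$.
\end{itemize}
\end{proposition}

\begin{proof}
For $z\in\Lambda_\theta$ and $s>0$, we have $|z-s|\gtrsim|z|+s$. The diagonal blocks of $zR(z,A)$ are therefore multiplications by uniformly bounded functions, and they form an R-bounded family. The remaining block has the entries
\begin{equation}\label{eq:entries}
 -\tau\,T(x,I)\,\frac{\sigma_x}{z-\sigma_x}\,\frac{z}{z-\rho_I}.
\end{equation}
Choose $k\in\Z$ with $4^{-k-1}<|z|\leq4^{-k}$. The product of the two fractions is bounded by a constant times
\[
 4^{-(x-k)_+}\,4^{-(k-\max I)_+}.
\]
For $x\in I$, this equals $4^{-|i-k|}$, where $i$ is the point of $[x,\max I]$ nearest to $k$. Hence \eqref{eq:entries} is dominated in modulus by the corresponding entry of $C\tau\sum_{j\in\Z}4^{-|j|}T_{k+j}$. Lemma~\ref{lem:T} now gives (a) and the upper bound in (b).

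For the lower bound, let $z_I:=-4^{-\max I}$, and let $f_I$ be $|I|^{1/p}$ times the unit vector at $I\in\II$. At $z=z_I$ and $x\in I$, the expression \eqref{eq:entries} is at least $\tau T(x,I)\cdot\frac12\cdot\frac23$. So $z_IR(z_I,A)f_I\geq\frac\tau31_I$ on $Y$, and
\[
 \Big\|\Big(\sum_I|z_IR(z_I,A)f_I|^2\Big)^{1/2}\Big\|_p\geq\frac\tau3(n+1)^{1/2}2^{n/p}.
\]
The $f_I$ have disjoint supports, so their square function has norm $(\sum_I|I|)^{1/p}=(n+1)^{1/p}2^{n/p}$. This proves (b).

For (c), take $f(\zeta):=\zeta^{i\pi/\log2}$. This function is bounded on $\Sigma_\nu$, with $f(\sigma_x)=1$ and $f(\rho_I)=-1$. The upper right block of $f(A)$ has the entries
\[
 -\tau\sigma_xT(x,I)\frac{f(\sigma_x)-f(\rho_I)}{\sigma_x-\rho_I}
 =-2\tau T(x,I)\frac{\sigma_x}{\sigma_x-\rho_I}\leq-2\tau T(x,I),
\]
since $\sigma_x>\rho_I$ for $x\in I$. Hence $\norm{f(A)}\geq2\tau\norm T$.
\end{proof}

\subsection{Matrices with two different angles}
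Fix $0<\varphi<\pi$ and $n\geq2$. Let $\mathbb T$ be the rooted tree of depth $n$ in which every vertex other than a leaf has $n$ children. Number the leaves $k=1,\dots,n^n$, and let $k_0,k_1,\dots,k_n=k$ be the path from the root to the leaf $k$. Define $S_k$ on $\ell^p(\mathbb T)$ by
\[
 (S_kf)(k_l):=f(k_{l+1})\quad(0\leq l<n),
\]
and $S_kf:=0$ at all other vertices. Then $S_k$ is a nilpotent contraction. Put
\[
 \beta:=n^{1/2-1/p},\qquad\gamma:=\varphi/\beta .
\]

Let $r_k$ be the coordinate functions on $\mathbb D:=\{-1,1\}^{n^n}$. Let $\Pi_k$ be the orthogonal projection onto the span of $r_k$, and $\Pi:=\sum_k\Pi_k$. On $\ell^p(\mathbb D\times\mathbb T)$, define
\[
 \tilde A_n:=(I-\Pi)\otimes I+\sum_k2^k\,\Pi_k\otimes e^{\gamma S_k}.
\]
This matrix is admissible. The degree is the depth in $\mathbb T$, and $D=(I-\Pi+\sum_k2^k\Pi_k)\otimes I$. In the estimates we may use the uniform probability measure on $\mathbb D$, since this changes no operator norm.

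\begin{lemma}\label{lem:S}
For all $l\geq0$ and all scalars $c_k$, we have
\[
 \Big\|\sum_kc_k\Pi_k\otimes S_k^l\Big\|\lesssim\beta^l\max_k|c_k|.
\]
\end{lemma}

\begin{proof}
Let $F\in\ell^p(\mathbb D\times\mathbb T)$. Put $f_k:=\mathbb E(r_kF)\in\ell^p(\mathbb T)$ and $\Phi:=(\sum_k|f_k|^2)^{1/2}$. Since $p>2$, Bessel's inequality gives $\norm\Phi_p\leq\norm F_p$.

Write $w\succ v$ if $w$ is a descendant of $v$ exactly $l$ generations below it. For $l=0$, this means $w=v$. There are at most $n^l$ such $w$, so
\[
 \Big(\sum_k|S_k^lf_k(v)|^2\Big)^{1/2}\leq\Big(\sum_{w\succ v}\Phi(w)^2\Big)^{1/2}
 \leq\beta^l\Big(\sum_{w\succ v}\Phi(w)^p\Big)^{1/p}.
\]
Each $w$ occurs for at most one $v$, so the $\ell^p$ norm of the left side is at most $\beta^l\norm F_p$. Khintchine's inequality, applied to $\sum_kc_kr_kS_k^lf_k$, completes the proof.
\end{proof}

\begin{proposition}\label{prop:B}
The matrices $\tilde A_n$ satisfy
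\begin{itemize}
\item[(a)] $\sup_n\sup_{z\in\Lambda_\theta}\norm{zR(z,\tilde A_n)}<\infty$ for every $\theta\in(0,\pi)$;
\item[(b)] $\sup_n\mathscr H_\nu(\tilde A_n)<\infty$ for every $\nu\in(\varphi,\pi)$;
\item[(c)] $\RR_\nu(\tilde A_n)\to\infty$ as $n\to\infty$, for every $\nu\in(0,\varphi)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $f$ be holomorphic near $(0,\infty)$, and expand $f(2^ke^w)=\sum_lc_{k,l}w^l$ at $w=0$. Since $S_k$ is nilpotent,
\begin{equation}\label{eq:fA}
 f(\tilde A_n)=f(1)(I-\Pi)\otimes I+\sum_k\sum_{l=0}^nc_{k,l}\gamma^l\,\Pi_k\otimes S_k^l .
\end{equation}
The first term has norm $\lesssim|f(1)|$, by Lemma~\ref{lem:S} with $l=0$.

If $f$ is bounded on $\Sigma_\nu$, Cauchy's estimate on the disc $|w|<\nu$ gives $|c_{k,l}|\leq\nu^{-l}\norm f_\infty$. By Lemma~\ref{lem:S}, the double sum has norm $\lesssim\sum_l(\varphi/\nu)^l\norm f_\infty$. This proves (b).

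In (a) we may discard finitely many $n$, since each matrix has its spectrum in $(0,\infty)$. So assume $\gamma\leq\theta/4$. Let $f(\zeta):=z/(z-\zeta)$ with $z\in\Lambda_\theta\setminus\{0\}$. For $|w|\leq\theta/2$,
\[
 \big|f(2^ke^w)-1_{\{2^k\leq|z|\}}\big|\lesssim\epsilon_k:=\min\big(2^k/|z|,\,|z|/2^k\big).
\]
Cauchy's estimate and $\norm{\Pi_k\otimes S_k^l}\leq1$ show that the $k$th term in \eqref{eq:fA} differs from $1_{\{2^k\leq|z|\}}\Pi_k\otimes I$ by an operator of norm $\lesssim\epsilon_k\sum_l2^{-l}$. Now $\sum_k\epsilon_k\lesssim1$, and $\sum_{2^k\leq|z|}\Pi_k\otimes I$ is bounded by Lemma~\ref{lem:S}. This proves (a).

For (c), take $z_k:=2^ke^{i\nu}$ and $F_k:=r_k\otimes\delta_k$, where $\delta_k$ is the unit vector at the leaf $k$. Then
\[
 z_kR(z_k,\tilde A_n)F_k=r_k\otimes g(\gamma S_k)\delta_k,\qquad
 g(w):=\frac1{1-e^{w-i\nu}}=\sum_lg_lw^l .
\]
At the root, this function has modulus $|g_n|\gamma^n$ for every $k$. The square function of these $n^n$ functions thus has norm at least $|g_n|\gamma^nn^{n/2}$. That of the $F_k$ has norm $n^{n/p}$. Hence $\RR_\nu(\tilde A_n)\geq|g_n|\varphi^n$. The function $g(w)-(i\nu-w)^{-1}$ is holomorphic for $|w|<2\pi-\nu$, so $|g_n|\nu^{n+1}\to1$. Since $\nu<\varphi$, (c) follows.
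\end{proof}

\subsection{Symmetrization}
When $p\neq2$, a change of measure turns a triangular matrix into a nearly self-adjoint one.

\begin{lemma}\label{lem:sym}
Let $A$ be admissible on $\ell^p(X)$, and let $\epsilon>0$. There are masses $m_x>0$ and a positive definite self-adjoint operator $M$ on $\ell^2(X,m)$, with no zero off-diagonal entry, such that
\[
 \norm{m^{1/p}Mm^{-1/p}-A}_{\ell^p(X)\to\ell^p(X)}\leq\epsilon .
\]
If the off-diagonal entries of $A$ are real and non-positive, those of $M$ can be taken negative.
\end{lemma}

\begin{proof}
For $0<g<1$, let $G$ be the diagonal matrix with entries $g^{\deg x}$, and define $m$ by $m^{1/p-1/2}=G$. The matrix $U_g:=G^{-1}UG$ has the entries $g^{\deg y-\deg x}U_{xy}$, so it tends to $0$ with $g$. Hence the Hermitian matrix $h:=D+U_g+U_g^*$ is positive definite for small $g$. The operator $M:=m^{-1/2}hm^{1/2}$ is then positive definite and self-adjoint on $\ell^2(X,m)$, and
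\[
 m^{1/p}Mm^{-1/p}=GhG^{-1}=A+GU_g^*G^{-1}.
\]
The $(y,x)$ entry of the last term is $g^{2(\deg y-\deg x)}\overline{U_{xy}}$, which also tends to $0$. Fix a small $g$. Then replace each zero off-diagonal entry of $h$ by the same sufficiently small negative number.
\end{proof}

\section{Stability of resolvent differences}\label{sec:stab}

From now on, fix $2<p<\infty$ and $\theta\in(\omega_p,\pi)$, and write $\Lambda:=\Lambda_\theta$. For a function $E$ on $\Lambda$ whose values are operators in $L^p$, put
\[
 \tnorm E:=\sup_{z\in\Lambda}(1+|z|)^{3/2}\norm{E(z)}_{L^p\to L^p}.
\]

\begin{definition}
A \emph{pair} $(K,V)$ consists of a reference operator $K$ and a bounded real function $V$ on a finite measure space. The pair is \emph{regular} if $\Lambda$ lies in the resolvent set of $K+V$, both in $L^2$ and in $L^p$. Its \emph{resolvent difference} is then
\[
 \DD(z):=R(z,K+V)-R(z,K),\qquad z\in\Lambda .
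\]
\end{definition}

For a regular pair, $K+V\geq0$ in $L^2$. Its resolvents in $L^2$ and $L^p$ agree on $L^p\subseteq L^2$.

\begin{lemma}\label{lem:stab}
Let $(K,V)$ be a regular pair on a space $Y$. For $\eta>0$, let $(K_\eta,V_\eta)$ be pairs on spaces $Y_\eta$, with $\sup_\eta\norm{V_\eta}_\infty<\infty$. Let $J=J_\eta$ be a linear map which is an isometry of $L^q(Y)$ into $L^q(Y_\eta)$ for every $1\leq q\leq\infty$. Suppose that, as $\eta\to0$,
\begin{equation}\label{eq:hyp}
 \norm{K_\eta^{-1}-JK^{-1}J^*}_{L^2\to L^2}\to0,\qquad
 \norm{V_\eta J-JV}_{L^2\to L^2}\to0 .
\end{equation}
Then $(K_\eta,V_\eta)$ is regular for small $\eta$, and $\tnorm{\DD_\eta-J\DD J^*}\to0$.
\end{lemma}

\begin{proof}
We have $J^*J=I$, and $J^*$ is a contraction in every $L^q$. The operators in \eqref{eq:hyp} are uniformly bounded in $L^\infty$. By interpolation, they also tend to zero in $L^p$. We argue in $L^p$; the same argument applies in $L^2$. Write $H:=K+V$ and $H_\eta:=K_\eta+V_\eta$, and let $v$ bound $\norm V_\infty$ and all $\norm{V_\eta}_\infty$.

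For $z\in\Lambda$ with $|z|\geq2C_0v$, the bound \eqref{eq:ref} gives $\norm{V_\eta R(z,K_\eta)}\leq1/2$. By a Neumann series, $R(z,H_\eta)$ exists and
\begin{equation}\label{eq:tail}
 \norm{\DD_\eta(z)}\leq2C_0^2v\,|z|^{-2}.
\end{equation}
The same holds for $\DD$.

Now let $z$ range over a compact subset of $\Lambda$. Uniformly in $z$, and in operator norm,
\[
 (H_\eta-z)K_\eta^{-1}=I+(V_\eta-z)K_\eta^{-1}
 =(I-JJ^*)+J(H-z)K^{-1}J^*+o(1).
\]
The main term on the right has the inverse $(I-JJ^*)+JK(H-z)^{-1}J^*$, which is bounded uniformly in $z$ and $\eta$. A second Neumann series shows that $H_\eta-z$ is invertible for small $\eta$, with
\[
 (H_\eta-z)^{-1}=K_\eta^{-1}\big[(I-JJ^*)+JK(H-z)^{-1}J^*+o(1)\big]
 =J(H-z)^{-1}J^*+o(1).
\]
This also applies with $V$ and $V_\eta$ replaced by $0$. Hence $\DD_\eta-J\DD J^*\to0$ uniformly on compact subsets of $\Lambda$. By \eqref{eq:tail}, the region $|z|\geq\varrho$ contributes $O(\varrho^{-1/2})$ to $\tnorm{\cdot}$, uniformly in $\eta$. The lemma follows.
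\end{proof}

We apply the lemma to the following operators. Let $O\subset\R^3$ be open, and let $\ba$ be a smooth real curl-free field on $O$. Denote by $K_O$ the operator of the form
\[
 \int_O|\nabla u-i\ba u|^2+|u|^2
\]
on its maximal domain in $L^2(O)\cap H^1_{\rm loc}(O)$. It is a reference operator. Indeed, $\ba$ is locally a gradient, and the truncation $u\mapsto\min(1,|u|)\operatorname{sgn}u$ commutes with multiplication by unimodular functions. So the truncation does not increase $|\nabla u-i\ba u|$. This is the criterion for $L^\infty$-contractivity of a symmetric semigroup \cite[Chapter 2]{Ou}, and $L^1$-contractivity follows by duality.

\section{$L^p$ theory for rooms and tubes}\label{sec:block}

In this section we realize a single admissible matrix. A \emph{block} is a bounded polyhedral Lipschitz domain in $\R^3$ which has a horizontal face at its greatest height and a horizontal face at its least height.

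\begin{proposition}\label{prop:block}
Let $A$ be admissible on $\ell^p(X)$, and let $\epsilon>0$. Then there are
\begin{itemize}
\item a block $O$ of diameter less than $\epsilon$ and a real function $V\in C_c^\infty(O)$,
\item a bounded smooth real curl-free field $\ba$ on $O$, which vanishes near the highest and lowest faces,
\item contractions $J:\ell^p(X)\to L^p(O)$ and $J^\dagger:L^p(O)\to\ell^p(X)$ with $J^\dagger J=I$,
\item a matrix $B$ on $\ell^p(X)$ which satisfies the bounds \eqref{eq:ref},
\end{itemize}
such that $(K_O,V)$ is a regular pair and its resolvent difference satisfies
\[
 \tnorm{\DD-J\big(R(\cdot,A)-R(\cdot,B)\big)J^\dagger}\leq1 .
\]
If the off-diagonal entries of $A$ are real and non-positive, one can take $\ba=0$.
\end{proposition}

\begin{proof}
\emph{The graph.} Let $X=\{1,\dots,N\}$. Since $(1+|z|)R(z,A)$ is bounded on $\Lambda$, Lemma~\ref{lem:sym} and a Neumann series give $m$ and $M$ such that
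\begin{equation}\label{eq:AM}
 \tnorm{R(\cdot,m^{1/p}Mm^{-1/p})-R(\cdot,A)}\leq1/2 .
\end{equation}
We are free to multiply all the masses by a common constant. For each $e=(x,y)$ with $x<y$, write $m_xM_{xy}=-c_ee^{-i\alpha_e}$ with $c_e>0$ and $\alpha_e\in\R$. If $M_{xy}<0$, take $\alpha_e=0$. Then $M=K+v$, where $v$ is real and diagonal and $K$ is the operator on $\ell^2(X,m)$ with the form
\[
 \fk(\xi):=\sum_{e=(x,y)}c_e|\xi_x-e^{-i\alpha_e}\xi_y|^2+\sum_xm_x|\xi_x|^2 .
\]
The truncation criterion shows that $K$ is a reference operator. The pair $(K,v)$ is regular, because $M$ is positive definite.

\emph{The domain.} For $x\in X$, let the room $G_x$ be the union of a lower bar, a column, and an upper bar:
\[
 (x,x+\tfrac12)\times(0,N+1)\times(-d_x,0),\qquad
 (x+\tfrac18,x+\tfrac38)^2\times[0,1],\qquad
 (0,N+1)\times(x,x+\tfrac12)\times(1,2).
\]
The rooms are Lipschitz domains with disjoint closures. After enlarging the masses by a common factor, we can choose $d_x>0$ so that $|G_x|=m_x$.

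For $e=(x,y)$ and small $\eta>0$, let $Q_e$ be the open axis-parallel square of area $\eta c_e$ centred at $(x+\frac14,y+\frac14)$. The tube $Z_e:=Q_e\times[0,1]$ joins the lower bar of $G_x$ to the upper bar of $G_y$. The union $O_\eta$ of all rooms and tubes is a block.

Let $h$ denote the third coordinate. Fix a smooth real function $\chi$ on $[0,1]$ which equals $0$ near $0$ and $1$ near $1$. Put $\ba:=(0,0,\alpha_e\chi'(h))$ on $Z_e$, and $\ba:=0$ on the rooms. Let $K_\eta$ be the reference operator with the form
\[
 \fk_\eta(u):=\frac1\eta\int_{O_\eta}|\nabla u-i\ba u|^2+\int_{O_\eta}|u|^2,\qquad u\in H^1(O_\eta).
\]
Define $J_0\xi:=\sum_x\xi_x1_{G_x}$. This is an isometry of $\ell^q(X,m)$ into $L^q(O_\eta)$ for all $q$, and $(J_0^*u)_x$ is the mean of $u$ over $G_x$. Let $V_\eta:=\sum_xv_x\zeta_{x,\eta}$, where $\zeta_{x,\eta}\in C_c^\infty(G_x)$ takes values in $[0,1]$ and tends to $1$ pointwise on $G_x$. The second condition in \eqref{eq:hyp} is then clear.

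\emph{Convergence.} We claim that
\begin{equation}\label{eq:conv}
 \norm{K_\eta^{-1}-J_0K^{-1}J_0^*}_{L^2\to L^2}\lesssim\eta^{1/4}.
\end{equation}
In this part of the proof, the constants depend on $M$ and the rooms, but not on $\eta$.

Let $f,g$ be unit vectors in $L^2(O_\eta)$. Put $u:=K_\eta^{-1}f$ and $\xi:=K^{-1}J_0^*g$. Then $\fk_\eta(u)\leq1$ and $\max_x|\xi_x|\lesssim1$. In particular, $\norm{\nabla u}_{L^2(G_x)}\leq\eta^{1/2}$. Poincar\'e's inequality and the trace embedding $H^1(G_x)\to L^4(\partial G_x)$ give
\begin{equation}\label{eq:trace}
 \norm{u-(J_0^*u)_x}_{L^2(G_x)}+\norm{u-(J_0^*u)_x}_{L^4(\partial G_x)}\lesssim\eta^{1/2}.
\end{equation}
Let $u_{e,x}$ be the mean of $u$ over the end of $Z_e$ which lies on $\partial G_x$. That end has area $\eta c_e$, so \eqref{eq:trace} and H\"older's inequality yield
\begin{equation}\label{eq:ends}
 |u_{e,x}-(J_0^*u)_x|\lesssim\eta^{1/4}.
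\end{equation}

On $Z_e$, write $u=e^{i\alpha_e\chi(h)}w$, so that $|\nabla u-i\ba u|=|\nabla w|$. Since $\norm u_{L^4(\partial G_x)}\lesssim1$, integration along vertical segments gives
\[
 \int_{Z_e}|u|^2\leq2\int_{Q_e\times\{0\}}|u|^2+2\int_{Z_e}|\partial_hw|^2\lesssim\eta^{1/2}.
\]
Together with \eqref{eq:trace}, this shows that
\begin{equation}\label{eq:proj}
 \norm{u-J_0J_0^*u}_2\lesssim\eta^{1/4}.
\end{equation}

Next define $\hat\xi\in H^1(O_\eta)$ by $\hat\xi:=\xi_x$ on $G_x$, and by
\[
 \hat\xi:=e^{i\alpha_e\chi(h)}\big((1-h)\xi_x+he^{-i\alpha_e}\xi_y\big)\quad\text{on }Z_e,\quad e=(x,y).
\]
Then $\norm{\hat\xi-J_0\xi}_2\lesssim\eta^{1/2}$. Integrating in $h$ on each tube, we find
\[
 \pair f{\hat\xi}=\fk_\eta(u,\hat\xi)
 =\sum_{e=(x,y)}c_e\big(u_{e,x}-e^{-i\alpha_e}u_{e,y}\big)
   \overline{\big(\xi_x-e^{-i\alpha_e}\xi_y\big)}+\pair u{\hat\xi}.
\]
By \eqref{eq:ends}, the right side equals
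\[
 \fk(J_0^*u,\xi)+O(\eta^{1/4})=\pair{J_0J_0^*u}g+O(\eta^{1/4}).
\]
The left side equals $\pair{J_0K^{-1}J_0^*f}g+O(\eta^{1/2})$. In view of \eqref{eq:proj}, this proves \eqref{eq:conv}.

\emph{Conclusion.} By Lemma~\ref{lem:stab}, for small $\eta$ the pair $(K_\eta,V_\eta)$ is regular and
\[
 \tnorm{\DD_\eta-J_0\big(R(\cdot,M)-R(\cdot,K)\big)J_0^*}\leq1/2 .
\]
Put $J:=J_0m^{-1/p}$, $J^\dagger:=m^{1/p}J_0^*$, and $B:=m^{1/p}Km^{-1/p}$. Since $m^{1/p}$ is an isometry of $\ell^p(X,m)$ onto $\ell^p(X)$, the matrix $B$ satisfies \eqref{eq:ref}. With \eqref{eq:AM}, we obtain the required estimate on $O_\eta$.

Finally, let $O:=\eta^{1/2}O_\eta$, and rescale $\ba$ to $\eta^{-1/2}\ba(\eta^{-1/2}\,\cdot\,)$. The dilation turns $K_\eta$ into $K_O$ and, after normalization, is an isometry of $L^p$ spaces. The diameter of $O$ is $O(\eta^{1/2})$, hence less than $\epsilon$ for small $\eta$.
\end{proof}

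\section{Proofs of the main results}\label{sec:proofs}

We begin with the transference theorem. The other results then follow from Section~\ref{sec:matrices}.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Multiplying each $A_j$ by a positive number, we may assume $\norm{A_j^{-1}}\leq1$. Since $R(z,A_j)=A_j^{-1}(zR(z,A_j)-I)$, the hypothesis \eqref{eq:unif} becomes
\begin{equation}\label{eq:unif2}
 \sup_j\sup_{z\in\Lambda}(1+|z|)\norm{R(z,A_j)}<\infty .
\end{equation}

\emph{Stacking the blocks.} Apply Proposition~\ref{prop:block} to $A_j$ with $\epsilon=2^{-j}$. This gives $\Omega_j$, $\ba_j$, $V_j$, $J_j$, $J_j^\dagger$, $B_j$, and $\DD_j$. Translate the blocks successively so that some point $P_j$ lies in the relative interior both of a highest face of $\Omega_j$ and of a lowest face of $\Omega_{j+1}$. The blocks then occupy disjoint open horizontal slabs, and their union is bounded.

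We shall open a window $W_j$, a small horizontal open disc centred at $P_j$ and contained in both faces. Set
\[
 \Omega^k:=\Omega_1\cup W_1\cup\dots\cup W_{k-1}\cup\Omega_k,\qquad
 \Omega:=\bigcup_k\Omega^k .
\]
These are bounded domains. On $\Omega_j$, put $\ba:=\ba_j$ and $V:=1+V_j$. Both extend smoothly across the windows. Since each pair $(K_{\Omega_j},V_j)$ is regular, the forms $\fh_j$ are non-negative. Hence Definition~\ref{def:H} provides an operator $H$. Note that $L^p(\Omega)$ is the $\ell^p$-sum of the spaces $L^p(\Omega_j)$, whatever the windows.

\emph{Choosing the windows.} Suppose that $W_1,\dots,W_{k-1}$ have been chosen, and that $(K_{\Omega^k},V-1)$ is regular, with resolvent difference $\DD^k$. For $k=1$ this holds with $\DD^1=\DD_1$.

Let $K':=K_{\Omega^k}\oplus K_{\Omega_{k+1}}$. Equip its form domain $\mathcal V:=H^1(\Omega^k)\oplus H^1(\Omega_{k+1})$ with the form norm. If $W_k$ has radius $\delta$, the form of $K_{\Omega^{k+1}}$ is the restriction of that of $K'$ to the closed subspace $\mathcal V_\delta$ of functions whose two traces agree on $W_k$. Therefore
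\[
 K_{\Omega^{k+1}}^{-1}=\mathbb P_\delta(K')^{-1},
\]
where $\mathbb P_\delta$ is the orthogonal projection of $\mathcal V$ onto $\mathcal V_\delta$.

A point has zero capacity in $\R^3$, so the functions vanishing near $P_k$ are dense in $\mathcal V$. Thus $\mathbb P_\delta\to I$ strongly as $\delta\to0$. The operator $(K')^{-1}:L^2\to\mathcal V$ is compact, being the adjoint of the embedding $\mathcal V\to L^2$, which is compact on a finite union of blocks. It follows that $K_{\Omega^{k+1}}^{-1}\to(K')^{-1}$ in operator norm in $L^2$.

We apply Lemma~\ref{lem:stab} with $J=I$. For small $\delta$, the pair $(K_{\Omega^{k+1}},V-1)$ is regular and
\begin{equation}\label{eq:step}
 \tnorm{\DD^{k+1}-\DD^k\oplus\DD_{k+1}}\leq2^{-k}.
\end{equation}
We fix such a $\delta$ and continue inductively.

\emph{Passing to the limit.} Let $H^{(k)}$ and $K^{(k)}$ be defined like $H$ and $K_\Omega$, but with only the windows $W_1,\dots,W_{k-1}$ open. For $z\in\Lambda$, put
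\[
 F(z):=\bigoplus_jJ_j\big(R(z,A_j)-R(z,B_j)\big)J_j^\dagger .
\]
By \eqref{eq:ref} and \eqref{eq:unif2}, we have $\norm{F(z)}\lesssim(1+|z|)^{-1}$ in $L^p(\Omega)$. For $z\in\Lambda\setminus\{0\}$, there holds on $L^p(\Omega)$
\begin{equation}\label{eq:level}
 R(z,H^{(k)})-R(z,K^{(k)})=\DD^k(z)\oplus\bigoplus_{j>k}\DD_j(z)=F(z)+E_k(z),
\end{equation}
where the last equality defines $E_k$. Proposition~\ref{prop:block} gives $\tnorm{E_1}\leq1$, and \eqref{eq:step} gives $\tnorm{E_{k+1}-E_k}\leq2^{-k}$. Hence $E_k$ converges in the norm $\tnorm{\cdot}$ to some $E$ with $\tnorm E\leq2$.

The forms of the operators $H^{(k)}$ are closed and non-negative. Each is a restriction of the preceding one, and the intersection of their domains is the domain of $\fh$, which is dense. By the monotone convergence theorem for forms \cite{Si}, $H^{(k)}\to H$ in the strong resolvent sense in $L^2(\Omega)$. Likewise $K^{(k)}\to K_\Omega$. Apply \eqref{eq:level} to a function in $L^p(\Omega)\subseteq L^2(\Omega)$ and let $k\to\infty$. We obtain
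\begin{equation}\label{eq:final}
 R(z,H)=R(z,K_\Omega)+F(z)+E(z)\quad\text{on }L^p(\Omega),\qquad z\in\Lambda\setminus\{0\}.
\end{equation}
The right side has norm $\lesssim(1+|z|)^{-1}$ in $L^p(\Omega)$. So \eqref{eq:final} is the resolvent of $H_p$. As it stays bounded near $z=0$, the operator $H_p$ is invertible. It is densely defined because $L^p$ is reflexive, and $\omega(H_p)\leq\theta$.

\emph{The two equivalences.} Let $\theta<\nu'<\nu<\pi$. The function $E$ is holomorphic in the interior of $\Lambda$, and
\[
 \int_{\partial\Sigma_{\nu'}}\norm{E(\zeta)}\,|\mathrm d\zeta|\lesssim\tnorm E\leq2 .
\]
For $z\in\Lambda_\nu\setminus\{0\}$, Cauchy's formula gives
\[
 zE(z)=\frac1{2\pi i}\int_{\partial\Sigma_{\nu'}}\frac z{z-\zeta}\,E(\zeta)\ud\zeta ,
\]
and the scalar kernel is uniformly bounded. By \eqref{eq:intR}, these operators form an R-bounded family. So do the operators $zR(z,K_\Omega)$, by \eqref{eq:ref}. In view of \eqref{eq:final}, $\RR_\nu(H_p)$ is finite if and only if the family of all $zF(z)$, $z\in\Lambda_\nu\setminus\{0\}$, is R-bounded. Now $F$ is an $\ell^p$-direct sum, $J_j$ and $J_j^\dagger$ are contractions with $J_j^\dagger J_j=I$, and $\RR_\nu(B_j)\leq C_0$. Hence the last condition holds if and only if $\sup_j\RR_\nu(A_j)<\infty$.

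For $f\in H_0^\infty(\Sigma_\nu)$, integrating \eqref{eq:final} gives
\[
 f(H_p)=f(K_\Omega)+\bigoplus_jJ_j\big(f(A_j)-f(B_j)\big)J_j^\dagger
 +\frac1{2\pi i}\int_{\partial\Sigma_{\nu'}}f(\zeta)E(\zeta)\ud\zeta .
\]
The operators $f(K_\Omega)$ and $f(B_j)$, and the integral, have norm $\lesssim\norm f_\infty$. The second equivalence follows in the same way as the first. The last assertion of the theorem is contained in Proposition~\ref{prop:block}.
\end{proof}

Invertibility, sectoriality, R-sectoriality, the bounded $H^\infty$ calculus, and the three angles are all preserved by taking adjoints. So is positivity of the semigroup. In the remaining proofs we may therefore assume $p>2$. We also use that finiteness of $\RR_\nu$ or $\mathscr H_\nu$ persists when $\nu$ increases.

\begin{proof}[Proof of Theorem~\ref{thm:MR}]
Apply Theorem~\ref{thm:transfer} to the matrices $A_{n,1}$, $n\geq1$. They satisfy \eqref{eq:unif} by Proposition~\ref{prop:A}(a). Their off-diagonal entries are non-positive, so we can take $\ba=0$. Since $\theta<\pi/2$, the operator $-H_p$ generates a bounded analytic semigroup. This semigroup is the restriction of $e^{-tH}$, hence positive. This proves (a).

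By Proposition~\ref{prop:A}(b), for every $\nu<\pi$,
\[
 \RR_\nu(A_{n,1})\geq\tfrac13(n+1)^{1/2-1/p}\longrightarrow\infty .
\]
So $H_p$ is not R-sectorial, and Theorem~\ref{thm:known}(a) gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nocalc}]
Use instead the matrices $A_{n,\tau}$ with $\tau=(n+1)^{1/p-1/2}$. Property (a) follows as before. Proposition~\ref{prop:A}(b) shows that $\sup_n\RR_\nu(A_{n,\tau})<\infty$ for every $\nu$. Hence $\omega_R(H_p)\leq\theta<\pi/2$, and $H_p$ has maximal regularity. By Proposition~\ref{prop:A}(c), we have $\mathscr H_\nu(A_{n,\tau})\gtrsim(n+1)^{1/2}$ for every $\nu<\pi$. So $H_p$ has no bounded $H^\infty$ calculus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:angle}]
For (a), multiply each $\tilde A_n$ by a positive number so that its inverse is a contraction. Let $A$ be the $\ell^p$-direct sum of these matrices. It is an invertible operator in $\ell^p$. Proposition~\ref{prop:B} gives
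\[
 \omega(A)=0,\qquad \omega_{H^\infty}(A)\leq\varphi,\qquad \omega_R(A)\geq\varphi .
\]
By Theorem~\ref{thm:known}(b), the last two angles equal $\varphi$. The space $L^p(0,1;\ell^p)$ is isometric to $L^p(0,1)$, and the pointwise extension of $A$ to it has the same properties.

For (b), apply Theorem~\ref{thm:transfer} to the matrices $\tilde A_n$, which satisfy \eqref{eq:unif} by Proposition~\ref{prop:B}(a). Then $H_p$ is invertible and $\omega(H_p)\leq\theta$. Parts (b) and (c) of that proposition give $\mathscr H_\nu(H_p)<\infty$ for $\nu\in(\varphi,\pi)$, and $\RR_\nu(H_p)=\infty$ for $\nu\in(\theta,\varphi)$. Theorem~\ref{thm:known}(b) again yields $\omega_R(H_p)=\omega_{H^\infty}(H_p)=\varphi$.
\end{proof}

\end{document}
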